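\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\cA}{\mathcal A}\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}\newcommand{\bt}{\mathbf t}\newcommand{\sg}{\sigma}
\newcommand{\eps}{\varepsilon}\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Mullins--Sekerka motion of interfaces\\ in the low-temperature Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
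\maketitle

\begin{abstract}
\noindent
We consider the Ising model on a periodic square lattice of side $N$, evolving by
exchanges of neighbouring spins at a fixed low temperature. We prove that on the
timescale $N^3$, the interfaces between the two phases follow the anisotropic
Mullins--Sekerka flow, for well-prepared initial laws and as long as this flow is
smooth. The coefficients are the equilibrium surface tension and the Green--Kubo
conductivity of the pure phases. The temperature, the interaction range and the rates
do not depend on $N$, and no gradient condition or convergence of energies at positive
times is assumed. The Gibbs--Thomson law is derived from an exactly conserved lattice
stress tensor and a classification of the local states of an interface. The
conductivity is identified by a characterisation of closed forms that holds at phase
coexistence.
\end{abstract}

\leftline{\small 2020 {\it Mathematical Subject Classification.\/} 60K35, 82C24
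(primary), 82C22, 35R35 (secondary)}
\noindent{\small{\it Keywords and phrases.\/} Kawasaki dynamics, interface,
Mullins--Sekerka flow, Gibbs--Thomson law, hydrodynamic limit, non-gradient system.}

\section{Introduction}

A binary mixture cooled well below its critical temperature separates into domains of
two pure phases. If the amount of each species is conserved, the interfaces can only
move when matter diffuses through the bulk. In the classical description~\cite{LS,MS},
the chemical potential is harmonic in each phase and proportional to the curvature on
the interface. A pattern of size $N$ then evolves in a time of order $N^3$. The standard
microscopic model for this phenomenon is the Ising model with Kawasaki
dynamics~\cite{Ka}, and its interfaces have long been expected to obey this law; see
in particular~\cite{Spohn}.

Rigorous results on conserved interfaces have relied on an additional small parameter.
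One can let the temperature go to zero, as in the theory of nucleation~\cite{BGH}. In
this regime, Berglund and Dutercq~\cite{BD} reduced a mass-conserving chain of bistable
diffusions to an exchange dynamics, described the motion of its interfaces, and left
open the case of higher-dimensional lattices. One can also let the range of the
interaction diverge, which gives a deterministic nonlocal equation~\cite{GL}, or start
from the Cahn--Hilliard equation, whose sharp interface limit was established
in~\cite{ABC}.

Much less is available for short-range models at fixed temperature. Hydrodynamic limits
concern the timescale $N^2$, on which curvature has no effect. They hold for gradient
diffusions~\cite{Re}, and for Kawasaki dynamics under a mixing condition that rules out
coexistence~\cite{VY}. In the coexistence region, the spectral gap with free boundary
conditions is exponentially small~\cite{CCM}. For the non-conservative Glauber
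dynamics, which has the advantage of being monotone, motion by curvature was proved at
zero temperature~\cite{LST}. At fixed low temperature, a polynomial bound on the
lifetime of a droplet was obtained only very recently~\cite{GG}.

Here we derive the Mullins--Sekerka flow from the planar Kawasaki dynamics at fixed low
temperature (Theorem~\ref{thm:main}). The difficulty is that the driving force is of
order $1/N$. The contribution of the thermal droplets that fill both phases must
therefore be computed with precision $o(1/N)$, for a law about which one only knows its
entropy and its Dirichlet form. Moreover the system is not of gradient type, and the
spectral gap estimate on which the non-gradient method rests is false at coexistence.

Several ingredients have precedents. The overall scheme is that of convergence of
gradient flows~\cite{SS}, closed by a relative energy argument modelled on~\cite{FHLS}.
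Closed forms are the central object of Varadhan's method~\cite{VY}. The algebraic
identity behind our stress tensor also underlies the directed Ising dynamics
of~\cite{Ku,GB}; for lattice stress tensors at criticality, see~\cite{CGS}. We use
cluster swapping as in~\cite{Sh}, intersections of independent interfaces as
in~\cite{GH}, and a two-point virial identity analogous to the interaction Morawetz
estimate~\cite{CKSTT}.

Section~\ref{sec:model} defines the model and states the main result.
Section~\ref{sec:static} describes all laws whose entropy and dissipation have the size
met along the evolution. Section~\ref{sec:dyn} deduces the motion of interfaces, and
Section~\ref{sec:concl} lists open questions. The longer proofs are in the appendix.

\medskip\noindent
\textbf{Notations:} We set $\T=\R^2/\Z^2$, and write $\theta_x$ for lattice shifts and
$B_r(x)$ for balls. The configuration $\sg^x$ is $\sg$ flipped at $x$, and $\sg^{xy}$
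has the spins at $x$ and $y$ exchanged. The corresponding increments of a function are
$\nabla_x$ and $\nabla_{xy}$. The sum of the four spins around $x$ is $h_x$. Constants
$c,C$ may depend on $\beta$ and on the rates, except in counting bounds of the form
$C^k$. The letter $q$ stands for constants that tend to $0$ as $\beta\to\infty$. We fix
a smooth cutoff $\vartheta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside
$[-\frac32,\frac32]$.

\section{Definition of the model}\label{sec:model}

Let $N$ be even, and let $\mu(\sg)\propto\exp(\beta\sum_{\langle xy\rangle}\sg_x\sg_y)$
be the Ising measure on $(\Z/N\Z)^2$. The Kawasaki dynamics has generator and Dirichlet
form
\[
 \mathcal LF=\sum_bc_b\nabla_bF\;,\qquad
 \cD(F)=\frac12\sum_b\mu\bigl[c_b(\nabla_bF)^2\bigr]\;,
\]
where $b$ runs over nearest-neighbour bonds. The rates $c_b(\sg)$ are positive, of
finite range, and satisfy detailed balance. They respect the symmetries of the lattice
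and the map $\sg\mapsto-\sg$. The Metropolis rates are an example. The magnetisation
profile is $\pi_N=N^{-2}\sum_x\sg_x\delta_{x/N}$.

Let $\mu^+$ be the plus phase on $\Z^2$ and $m_*=\mu^+[\sg_0]$. The \emph{conductivity}
is given by the Green--Kubo formula
\begin{equation}\label{eq:GK}
 \kappa=\inf_{F\text{ local}}\ \frac12\sum_{b=\{0,e_1\},\{0,e_2\}}
 \mu^+\Bigl[c_b\Bigl(\nabla_b\sum_x\bigl(x_1\sg_x+F\circ\theta_x\bigr)\Bigr)^2\Bigr]\;.
\end{equation}
It is positive, see Appendix~\ref{app:slope}. Let $\tau$ be the surface tension,
extended to a $1$-homogeneous function on $\R^2$, and let
$P(\Omega)=\int_{\partial\Omega}\tau(n)$. Besides the standard low-temperature
description of $\mu$ and $\mu^+$ (Peierls bounds and exponential mixing, see~\cite{FV}),
we use the following equilibrium results~\cite{DKS,PV,BIV}.
\begin{itemize}
\item[(E1)] The function $\tau$ has the symmetries of the lattice, is smooth away from
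$0$, and satisfies $\tau+\tau''>0$ as a function of the angle. At the dual temperature,
$\langle\sg_0\sg_x\rangle_{\beta^*}\le e^{-\tau(x)}$.
\item[(E2)] Consider the strip $\Z\times\{1,\dots,L-1\}$, with boundary spins $+1$ at
$(i,0)$ for $i\le0$ and at $(i,L)$ for $i\le a$, and $-1$ elsewhere. Let $Z_L(a)$ be
its partition function relative to plus boundary conditions. Then
$-L^{-1}\log Z_L(a)\to\tau(\alpha,1)$ when $a/L\to\alpha$.
\item[(E3)] If $\Omega\subset\T$ is smooth and $\mathcal O$ is a weak neighbourhood of
$m_*(2\cdot1_\Omega-1)$, then
$\liminf N^{-1}\log\mu(\pi_N\in\mathcal O)\ge-P(\Omega)$.
\end{itemize}

Let $H_\tau$ be the product of $\tau+\tau''$ and the curvature, counted positively for
convex sets. A \emph{smooth Mullins--Sekerka flow} is a smoothly evolving family of
smooth sets $\emptyset\ne\Omega_t\subsetneq\T$, $t\in[0,T]$, such that
\begin{equation}\label{eq:MS}
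 2m_*\,\partial_t1_{\Omega_t}=\kappa\Delta\bar u\quad\text{in distributions}\;,\qquad
 2m_*\bar u=H_\tau\quad\text{on }\partial\Omega_t\;.
\end{equation}
Here $\bar u$ is continuous, and smooth up to the interface on either side.

\begin{theorem}[Interface dynamics]\label{thm:main}
There is a $\beta_0$ such that the following holds for every fixed $\beta\ge\beta_0$.
Let $(\Omega_t)_{t\le T}$ be a smooth Mullins--Sekerka flow, and let $\nu^N_t$ be the
law of the Kawasaki dynamics at time $N^3t$. Assume that under $\nu_0^N$ the total
magnetisation is deterministic, that $\pi_N\to m_*(2\cdot1_{\Omega_0}-1)$ weakly in
probability, and that the relative entropy satisfies
\[
 \limsup_{N\to\infty}N^{-1}H(\nu^N_0|\mu)\le P(\Omega_0)\;.
\]
Then for every $t\in[0,T]$,
\[
 \pi_N\to m_*(2\cdot1_{\Omega_t}-1)\qquad\text{weakly, in $\nu^N_t$-probability}\;.
\]
Furthermore, $N^{-1}H(\nu^N_t|\mu)\to P(\Omega_t)$ for every $t<T$.
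\end{theorem}

\begin{remark}
Such initial laws exist for every smooth $\Omega_0$. By (E3), it suffices to condition
$\mu$ on a slowly shrinking neighbourhood of the profile, and then on the most likely
value of the magnetisation.~$\lozenge$
\end{remark}

\section{States of bounded dissipation}\label{sec:static}

Time plays no role in this section. We consider laws $\nu=f\mu$, each carried by one
value $M$ of the total magnetisation, such that
\begin{equation}\label{eq:B}
 H(\nu|\mu)\le CN\;,\qquad \cD(\sqrt f\,)\le CN^{-2}\;.
\end{equation}
We use two small absolute constants: $a_0$ is chosen first, then $\delta$, and finally
$\beta_0$ is taken large. Put $\ell=\lfloor\delta\log N\rfloor$. Thus a counting factor
$C^\ell$ is an arbitrarily small power of $N$, whereas $q^\ell\le N^{-100}$.

\subsection{Clusters}

A site is even or odd according to the parity of $x_1+x_2$. Write $s$ for the
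restriction of $\sg$ to odd sites. Given $s$, the even spins are independent under
$\mu$, and $\mu(s)\propto\prod_{x\text{ even}}\cosh\beta h_x$. The four bonds at an
even site form its \emph{star}. An even site is \emph{active} if $|h_x|<4$, and
\emph{neutral} if $h_x=0$. The sign of $s$ changes along closed \emph{curves} made of
diagonal steps, whose vertices are the active sites.

We always consider $\sg$ together with an independent sample $\sg'$ of $\mu$, and write
$\E_0$ for expectations under $\mu\otimes\mu$. Let $\cA$ be the set of sites active in
$\sg$ or in $\sg'$. Two even sites are linked if their sup-distance is at most $10$,
and the connected components of $\cA$ are the \emph{clusters}. A cluster is
\emph{small} if it has at most $\ell$ sites, and a small cluster is \emph{medium} if it
has at least $\ell/20$ sites. Let $K$ be the union of the clusters that are not small.

\emph{Erasing} a cluster means removing its curves from $s$ and $s'$, by flipping the
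odd spins they enclose. Let $\bar s,\bar s'$ be the result of erasing all small
clusters, with $\bar s_x=\bar s_{x+e_1}$ for even $x$. We view $\chi_N=(1+\bar s)/2$ as
a function on $\T$. \emph{Swapping} a small cluster, or an even site outside $\cA$,
means exchanging the products $\sg_x\sg_y$ and $\sg'_x\sg'_y$ on its stars, with
$\bar s,\bar s'$ fixed. Swaps preserve $\mu\otimes\mu$ and $\cA$. Finally, set
\[
 \cN=\max_S\bigl(|S\cap\cA|-a_0|S|\bigr)\;,
\]
where $S$ runs over sets of even sites whose components all have at least $a_0\ell$
sites. Then $|K|\le2\cN$, and a spin flip changes $\cN$ by at most $4$.

\begin{lemma}[Pure phases]\label{lem:bulk}
Assume only $H(\nu|\mu)\le CN$. Under $\nu\otimes\mu$, the mean of $\cN$ is $O(N)$, and
$\chi_N$ is tight in $L^1$. For every local $F$, the function
$x/N\mapsto F(\bar s_x\theta_x\sg)$, $x\in(2\Z)^2$, converges weakly to $\mu^+[F]$ in
probability. In particular $\pi_N-m_*(2\chi_N-1)\to0$.
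\end{lemma}

\subsection{The chemical potential}

Define
\begin{gather*}
 m_x=\tanh\beta h_x\;,\qquad\tilde\sg_x=\sg_x-m_x\;,\qquad v_x=1-m_x^2\;,\qquad
 \hat f=\mu[f|s]\;,\\
 \cM=\mu\Bigl[\sum_x\sg_x\Big|s\Bigr]\;,\qquad
 \lambda=\frac{M-\cM}{\sum_{x\text{ even}}v_x}\;,\qquad
 \zeta=\frac{1_{\{\cN\le N\log N\}}}{1+N|\lambda|}\;.
\end{gather*}
A flip changes $\lambda$ by $O(N^{-2})$. Let $S$ be a connected set of at most $10\ell$
even sites, within distance $1$ of a site $y$, with $|S\cap\cA|\ge\ell/20$. A
\emph{move at $y$} either flips $s_y$ (if $y$ is odd), or erases a family of small
clusters contained in $S$. No move at $y$ is allowed if there is no such $S$. A move is
specified by $y$ and by its effect, and $s^\circ$ denotes the resulting value of $s$.

\begin{prop}[Linear response]\label{prop:LR}
There are functions $u_x(s)$ such that
\begin{gather}
 \nu\Bigl[\sum_{\langle xy\rangle}(u_x-u_y)^2+N^{-2}\sum_x(u_x-\lambda)^2\Bigr]
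 \le CN^{-2}\;,\label{eq:uH1}\\
 \E_0\Bigl[\zeta\sum_{\rm moves}\bigl|\hat f(s)-\hat f(s^\circ)
 -\hat f(s^\circ)u_y(s^\circ)\bigl(\cM(s)-\cM(s^\circ)\bigr)\bigr|\Bigr]\le N^{-1/5}\;,
 \label{eq:LR}\\
 \E_0\Bigl[\zeta\sum_{\rm moves}\hat f(s^\circ)|u_y(s^\circ)|\Bigr]\le N^{1/40}\;.
 \label{eq:LR2}
\end{gather}
\end{prop}

The last two results are proved in Appendix~\ref{app:A}. The even spins serve there
both as a reservoir of particles and as a gauge of the chemical potential.

\subsection{Interface states}

The \emph{contours} of $\sg$ are the usual Peierls contours, split at crossings along a
fixed diagonal, and oriented with the plus spins on the left. They are disjoint simple
paths of a hexagonal lattice. On $\Z^2$, we let $K$ be the union of the infinite
clusters and obtain $\bar s$ by erasing the finite ones. Both are recorded as marks
when we speak of local convergence.

\begin{definition}
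An \emph{interface state} is a measure on pairs $(\sg,\pm\sg')$ on $\Z^2$ that is
invariant under $(2\Z)^2$ and satisfies the DLR equations in both components. It is
carried by pairs for which $K\neq\emptyset$ and $\sg'$ has no infinite contour, and it
gives finite mass to $\{K\cap B_r(0)\ne\emptyset\}$ for every $r$.
\end{definition}

These measures have infinite total mass, unless they vanish. We associate with a unit
tangent $\bt$ the normal $n=(\bt_2,-\bt_1)$ and the vector $p=\nabla\tau(\bt)$. With
$\gamma=\tanh2\beta$, $D^+_y=\sg_y\sg_{y+e_1+e_2}$ and $D^-_y=\sg_{y+e_1}\sg_{y+e_2}$,
define the \emph{stress tensor} and its excess by
\begin{gather*}
 T_{ii}(y)=\tfrac\gamma2(D^-_y+D^+_y)-\sg_y\sg_{y+e_i}\;,\qquad
 T_{12}(y)=T_{21}(y)=\tfrac\gamma2(D^-_y-D^+_y)\;,\\
 \mathsf S(y)=\mu[T(y)\,|\,\bar s']-\mu[T(y)\,|\,\bar s]\;.
\end{gather*}
In the last line, the conditional expectation given the odd spins is evaluated at
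$\bar s'$ and at $\bar s$. Note that $\mathsf S(y)=0$ unless $y$ is next to $K$.

\begin{prop}[Classification]\label{prop:class}
There is a vaguely continuous family $(\Lambda^n)_{n\in S^1}$ of ergodic interface
states, of which every interface state is a mixture. Under $\Lambda^n$ there is exactly
one infinite cluster, and $\sg$ has exactly one infinite contour, with direction $\bt$.
Normalise $\Lambda^n$ by macroscopic length, and write $\langle\cdot\rangle_n$ for
densities per unit length. Then $c\le\langle1_K\rangle_n\le C$ and
\begin{equation}\label{eq:stress}
 \langle\mathsf S_{ij}\rangle_n=\frac{2}{\cosh2\beta}\sinh(p_i)\,\bt_j
 =a(\bt)\,\bt_i\bt_j\;,\qquad a(\bt)>0\;.
\end{equation}
\end{prop}

The proof is in Appendices~\ref{app:class} and~\ref{app:stress}.

\subsection{Closed forms}

A \emph{form} is a family $\omega_b\in L^2(\mu^+)$, covariant under $(2\Z)^2$. Its
squared norm is the density per site of $\frac12\sum_b\mu^+[c_b\omega_b^2]$. It is
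\emph{closed} if its sum along every cycle of exchanges vanishes, and \emph{exact} if
$\omega_b=\nabla_b\sum_{x\in(2\Z)^2}F\circ\theta_x$ with $F$ local.

\begin{theorem}[Closed forms at coexistence]\label{thm:closed}
Every closed form is the sum of $\nabla_b\sum_x(\mathbf a\cdot x)\sg_x$, for some
$\mathbf a\in\R^2$, and of a limit of exact forms. Consequently
$\|\omega\|^2\ge\kappa|\mathbf a|^2$.
\end{theorem}

We prove this in Appendix~\ref{app:closed}. The spectral gap is replaced by the
Efron--Stein inequality for swaps.

\subsection{The Gibbs--Thomson law}

A \emph{phase configuration} consists of an indicator function $\chi$ on $\T$ and a
finite measure $V$ on $\T\times S^1$, such that $\int\chi\dv X=\int X\cdot n\,dV$ for
all smooth vector fields $X$. It satisfies the \emph{Gibbs--Thomson law} with potential
$u\in H^1(\T)$ if the spatial marginal of $V$ is in $H^{-1}$ and
\begin{equation}\label{eq:GT}
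 \sum_{i}\int\sinh(p_i)\,\bt\cdot\nabla\xi_i\,dV
 =2m_*\sum_{i}\int u\cosh(p_i)\,n_i\,\xi_i\,dV
\end{equation}
for all smooth $\xi$. We call $V$ \emph{degenerate} if the right-hand side with $u=1$
vanishes for all $\xi$. Along a smooth curve, the derivative of $p$ is $-H_\tau n$. In
that case~\eqref{eq:GT} says exactly that $2m_*u=H_\tau$.

\begin{theorem}[Limits at bounded dissipation]\label{thm:static}
Assume that $N^{-1}H(\nu|\mu)\to\mathsf e$ and $4N^2\cD(\sqrt f\,)\to\mathsf D$. Along
a subsequence, there are a random phase configuration $(\chi,V)$ and a random
$u\in H^1(\T)$ with the following properties.
\begin{enumerate}
\item The profile $\pi_N$ converges in law to $m_*(2\chi-1)$.
\item For every smooth $X$ such that $X(x)\cdot n\le\tau(n)$ for all $(x,n)$,
\[
 \mathsf e-\E\int\chi\dv X\ge c\,\E\int\bigl(\tau(n)-X\cdot n\bigr)dV\;.
\]
\item Almost surely, either $V$ is degenerate or the Gibbs--Thomson law holds.
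\item $\kappa\,\E\|\nabla u\|_2^2\le\mathsf D$.
\end{enumerate}
\end{theorem}

Part~1 follows from Lemma~\ref{lem:bulk}. The other parts are proved in
Appendices~\ref{app:energy}, \ref{app:GT} and~\ref{app:slope}.

\section{Analysis of the dynamics}\label{sec:dyn}

\subsection{Continuity equation}

Write $\nu^N_t=f_t\mu$ and $\mathsf D_N(t)=4N^2\cD(\sqrt{f_t}\,)$. The entropy
production inequality reads
\begin{equation}\label{eq:EP}
 N^{-1}H(\nu^N_t|\mu)+\int_0^t\mathsf D_N\le N^{-1}H(\nu^N_0|\mu)\;.
\end{equation}

\begin{lemma}\label{lem:kin}
Along a subsequence, for every $t\le T$, $N^{-1}H(\nu^N_t|\mu)$ has a limit
$\mathsf e(t)$, and the profile converges in law to $m_*(2\chi_t-1)$. Here $\chi_t$ is
a random indicator function whose law is continuous in $t$. There is a function
$w=w(t,\chi_t)\in H^1(\T)$, harmonic wherever $\chi_t$ is locally constant, such that
\begin{gather*}
 2m_*\partial_t\E\chi_t=\kappa\Delta\E w\;,\\
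 \mathsf e(t)+\frac12\int_0^t\Bigl(\kappa\,\E\|\nabla w\|_2^2
 +\liminf_N\mathsf D_N\Bigr)\le\mathsf e(0)\;.
\end{gather*}
\end{lemma}

The proof is in Appendix~\ref{app:kin}.

\subsection{Comparison with the smooth flow}\label{ssec:comp}

Here and in Appendix~\ref{app:stab}, we absorb the factor $2m_*$ into $u,w,\bar u$, and
the factor $\kappa/4m_*^2$ into the time. Thus $2m_*$ and $\kappa$ are replaced by $1$.

Let $\bar\chi=1_{\Omega_t}$ and $\bar\Gamma=\partial\Omega_t$. Let $\mathsf d$ be a
smooth truncation of the signed distance to $\bar\Gamma$, negative inside $\Omega_t$
and positive outside. Near $\bar\Gamma$ put $\bar n=\nabla\mathsf d$. Let $X$ be
$\nabla\tau(\bar n)$ times a nonnegative cutoff, which equals $1-\mathsf d^2$ near
$\bar\Gamma$ and is less than $1$ elsewhere. The relative energy is
\[
 \cE(\chi,V)=\int(\tau-X\cdot n)\,dV+\int\mathsf d\,(\chi-\bar\chi)\ge0\;.
\]
Since $\dv X=H_\tau=\bar u$ on $\bar\Gamma$, we can choose $C_*$ with
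$|\bar u-\dv X|\le(C_*-1)|\mathsf d|$. We set $\bar\psi=\bar u-C_*\mathsf d$.

\begin{prop}[Stability]\label{prop:stab}
Let $(\chi,V)$ be a phase configuration and $u,w\in H^1(\T)$. Assume that $V$ is
degenerate or satisfies the Gibbs--Thomson law with potential $u$, and that $w$ is
harmonic wherever $\chi$ is locally constant. Then, uniformly in $t\le T$,
\[
 \mathcal R:=-\tfrac12\|\nabla w\|_2^2-\tfrac12\|\nabla u\|_2^2
 +\int\nabla w\cdot\nabla\bar\psi-\int\partial_t\bar\psi\,(\chi-\bar\chi)
 \le C\,\cE(\chi,V)\;.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a subsequence as in Lemma~\ref{lem:kin}, and set
\[
 \mathfrak E(t)=\mathsf e(t)-P(\Omega_t)-\E\int\bar\psi\,(\chi_t-\bar\chi)\;.
\]
By assumption $\mathfrak E(0)\le0$. By~\eqref{eq:EP}, $\liminf\mathsf D_N(t)$ is finite
for almost every $t$. For such a $t$, apply Theorem~\ref{thm:static} along a
subsequence realising the lower limit. Since $P(\Omega_t)=\int\bar\chi\dv X$, part~2
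gives $\mathfrak E(t)\ge c\,\E\,\cE(\chi_t,V)$.

As $\bar\psi=H_\tau$ on $\bar\Gamma$, the derivative of
$\int\bar\psi\bar\chi-P(\Omega_t)$ is $\int\partial_t\bar\psi\,\bar\chi$.
Lemma~\ref{lem:kin}, parts~3 and~4, and Proposition~\ref{prop:stab} therefore yield
$\mathfrak E(t)\le C\int_0^t\mathfrak E$. By Gronwall's lemma, $\mathfrak E=0$ almost
everywhere. Thus $\chi_t=\bar\chi$ almost surely and $\mathsf e(t)=P(\Omega_t)$, for
almost every $t$. The first identity extends to all $t$ by continuity, and the second
to all $t<T$ because $\mathsf e$ is monotone. These limits do not depend on the
subsequence.
\end{proof}

\section{Conclusion}\label{sec:concl}

Two features of the result are worth recording.
\begin{itemize}
\item The rates enter the limit only through the number $\kappa$. Up to a change of the
time unit, all Kawasaki dynamics move interfaces in the same way.
\item The Gibbs--Thomson law is a static consequence of the bounds~\eqref{eq:B}.
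Theorem~\ref{thm:static} and Lemma~\ref{lem:kin} hold for all times and for all initial
laws of entropy $O(N)$ and fixed magnetisation.
\end{itemize}

We do not identify the motion beyond the first singularity of~\eqref{eq:MS}. The stress
identity holds at all temperatures, but our treatment of thermal droplets requires a
large $\beta$. That identity is specific to the planar Ising model, so that the proof
does not cover the continuous spins of~\cite{BD}. In dimension three, where
low-temperature interfaces have facets, one should expect a different behaviour.

\appendix

\section{Proofs: Clusters and chemical potential}\label{app:A}

\subsection{Pure phases}

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
In the random-cluster coupling, bonds with different spins are closed. Hence under
$\mu\otimes\mu$ the set $\cA$ is dominated by a Bernoulli field of density $q$, and
\[
 \E_0e^{b(|S\cap\cA|-a_0|S|)}\le\bigl((1+qe^b)e^{-ba_0}\bigr)^{|S|}\;.
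\]
Taking $b$ and then $\beta$ large and summing over $S$, we get $\E_0e^{b\cN}\le2$. The
entropy inequality bounds the mean of $\cN$. As $\bar s$ only changes sign next to $K$,
the perimeter of $\chi_N$ is tight.

For a bounded $\varphi$, sum
$\varphi(x/N)[F(\bar s_x\theta_x\sg)-F(\bar s'_x\theta_x\sg')]$ over those $x$ whose
distance to $K$ exceeds the range of $F$. Given the orbit of the pair under swaps, this
is an odd function of independent fair signs, each of which changes it by $O(\ell^2)$.
By the bounded difference inequality, it exceeds $\eps N^2$ with
$\mu\otimes\mu$-probability at most $2e^{-c\eps^2N^2/\ell^4}$. It is thus $o(N^2)$ in
$\nu\otimes\mu$-probability. Finally, $\bar s'$ is the majority sign of $\sg'$ outside
$o(N^2)$ sites, so the claim follows from the law of large numbers for $\mu$.
\end{proof}

\subsection{Two constructions of paths}

The first is a form of the moving particle lemma of~\cite{SY}.

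\begin{lemma}\label{lem:MP}
Let $z_0,\dots,z_k$ be a self-avoiding path of even sites with diagonal steps, and fix
$s$. The exchange $(z_0z_k)$ is a product of exchanges $(z_iz_{i+1})$, each used at most
$C$ times, such that every partial product changes $\mu(\cdot|s)$ by a factor at most
$C$.
\end{lemma}

\begin{proof}
Use induction on the number of values, at most five, that $h$ takes at the interior
sites. Let one of these values occur at $i_1<\dots<i_r$. Put $i_0=0$, $i_{r+1}=k$ and
$t_j=(z_{i_j}z_{i_{j+1}})$. Then $(z_0z_k)=t_0\cdots t_{r-1}t_rt_{r-1}\cdots t_0$. All
factors but three preserve $\mu(\cdot|s)$, and the induction hypothesis applies to each
factor.
\end{proof}

Exchanges involving odd sites reduce to this case by boundedly many neighbouring
exchanges.

\begin{lemma}\label{lem:sweep}
Let $A$ be a finite planar set such that all its boundary bonds join different spins of
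$\sg$. If the spins of $A$ are flipped one at a time in lexicographic order, every
intermediate configuration has weight at least $e^{-2\beta}$ times that of $\sg$.
\end{lemma}

\begin{proof}
Between the flipped and the unflipped part of $A$, there is at most one horizontal
bond, and at most one vertical bond per column. In each column containing such a bond,
the disagreement below the lowest site of $A$ has been removed.
\end{proof}

\subsection{Construction of the potential}\label{app:u}

Let $g=\sqrt f$. Give a diagonal pair $e$ of even sites the length
$\varpi_e=(\mu[(\nabla_eg)^2|s]/\hat f)^{1/2}$, and let $d$ be the resulting path
distance. An odd site $y$ is identified here with $y+e_1$. Conditional quantities are
set to $0$ where $\hat f=0$. The effective resistance of the torus is $O(\log N)$, so
\begin{equation}\label{eq:varpi}
 \nu\Bigl[\sum_e\varpi_e^2\Bigr]\le\frac C{N^2}\;,\qquad
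 \max d^{\,2}\le C\log N\sum_e\varpi_e^2\;,\qquad \nu[\lambda^2]\le\frac CN\;.
\end{equation}
The last bound is the entropy inequality, because
$M-\cM=\sum_{x\text{ even}}\tilde\sg_x$ on the support of $\nu$. Put
\[
 \cU=|\lambda|+N^{-1}+\max d\;,\qquad \eps_*=\cU(N^{-1/4}+\cU)\;,\qquad
 \|F\|_s=\nu[F^2|s]^{1/2}\;.
\]

For non-adjacent sites $x,z$, let
$Q_{xz}=\tilde\sg_x(1-m_z\sg_z)-\tilde\sg_z(1-m_x\sg_x)$. This function vanishes when
$\sg_x=\sg_z$, and has mean zero given the other spins. Hence, conditionally on these,
\begin{equation}\label{eq:Q}
 \bigl|\mu[fQ_{xz}]\bigr|\le C\mu\bigl[g|\nabla_{xz}g|\bigr]\;.
\end{equation}
If $x,z$ are even and $F$ does not depend on $\sg_x,\sg_z$, Lemma~\ref{lem:MP} gives
$|\nu[FQ_{xz}|s]|\le C\|F\|_s\,d(x,z)$.

Let $x$ be even, and let $F$ depend on $s$ and on at most $N$ even spins other than
$\sg_x$. Average $Q_{xz}$ over all the remaining even sites $z$. The average of
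$\tilde\sg_z$ is $O(|\lambda|+1/N)$ on the support of $\nu$. The average of
$1-m_z\sg_z$ is bounded below, and depends on each spin by $O(N^{-2})$, so we may
divide by it. This yields
\begin{equation}\label{eq:crude}
 \bigl|\nu[F\tilde\sg_x|s]\bigr|\le C\,\cU\,\|F\|_s\;.
\end{equation}

Let $\mathcal B_y$ be the set of even sites at distance between $N^{1/4}$ and
$2N^{1/4}$ from $y$. Let $Z$ be an average over $\mathcal B_y$ of the $\tilde\sg_z$,
with bounded coefficients depending on $s$. Expanding one factor of $Z^2$ and
using~\eqref{eq:crude}, we find $\|Z\|_s\le C(N^{-1/4}+\cU)$. Thus, if $F$ is bounded
and local and $FZ$ does not depend on the even spin $\sg_x$,
\begin{equation}\label{eq:second}
 \bigl|\nu[FZ\tilde\sg_x|s]\bigr|\le C\eps_*\;.
\end{equation}

Set $\alpha_z=\tilde\sg_z/v_z$ and $\alpha'_z=m_z\alpha_z$. Let
$\bar\alpha_y,\bar\alpha'_y$ be their averages over $\mathcal B_y$, and
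$U_y=\nu[\bar\alpha_y|s]$. The definition of $Q$ can be rewritten in two ways:
\begin{equation}\label{eq:alg}
 \tilde\sg_x=\frac{Q_{xz}}{v_z}+(1-m_x\sg_x)\alpha_z+\tilde\sg_x\alpha'_z\;,\qquad
 \alpha_x-\alpha_z=\frac{Q_{xz}}{v_xv_z}-(m_x-m_z)\alpha_x\alpha_z\;.
\end{equation}
Let $\eps_y$ be the average of $d(y,\cdot)$ over $\mathcal B_y$, plus the mean of this
quantity over all $y$. Then $\nu[\sum_y\eps_y^2]\le CN^{-3/2}$. Averaging the second
identity over $z$ gives, for even $x$,
\[
 \bigl|\nu[\alpha_x|s]-U_y\bigr|\le C\bigl(d(x,y)+\eps_y+\eps_*\bigr)\;.
\]
Therefore $\min_{y'}(U_{y'}+C\eps_{y'}+Cd(y,y'))$, which is Lipschitz in $y$ for $d$,
differs from $U_y$ by at most $C(\eps_y+\eps_*)$. Now the mean of $\nu[\alpha_x|s]$
over even $x$, with weights $v_x$, equals $\lambda$. We define $u_y$ by adding to the
above minimum the constant that makes its own weighted mean equal to $\lambda$.
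Then~\eqref{eq:uH1} follows from the Poincar\'e inequality, and
\begin{equation}\label{eq:uU}
 |u_y-U_y|\le C(\eps_y+\eps_*)\;,\qquad
 \bigl|u_x-\nu[\alpha_x|s]\bigr|\le C(\eps_x+\eps_*)\quad(x\text{ even})\;.
\end{equation}

\begin{lemma}\label{lem:flip}
Let $F_y=U_y\hat f$. Fix a vector $y'-y$ of length at most $\log^2N$, and let $y$ run
over the sites for which $y'$ is odd. Let $w_y(s)$ be weights that do not depend on
$s_{y'}$, with $0\le w_y\le N^{1/200}$ and
$\sum_yw_y\le N^{1+1/200}/(1+N|\lambda|)$. Then
\[
 \sum_y\mu\Bigl[w_y\bigl(|\nabla_{y'}\hat f-F_y\nabla_{y'}\cM|+|\nabla_{y'}F_y|
 +|F_y-u_y\hat f|\bigr)\Bigr]\le CN^{-0.24}\;.
\]
\end{lemma}

\begin{proof}
Call a family of terms negligible if its weighted sum obeys this bound.
By~\eqref{eq:varpi}, $\eps_*\hat f$ is negligible. By Cauchy--Schwarz and
Lemma~\ref{lem:MP}, so are $\eps_y\hat f$ and $\mu[g|\nabla_{xz}g|\,|s]$, for $x,z$ at
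fixed positions within distance $2N^{1/4}$ of $y$. This settles the third term.

Let $\Sigma$ consist of $y'$ and its four neighbours. Let $\phi$ be a bounded function
of the spins within distance $2$ of $y'$, with mean zero given the spins outside
$\Sigma$. We can write $\phi=\sum_{x\in\Sigma}\phi_x\tilde\sg_x$ with $\phi_x$ bounded
and independent of $\sg_x$. Indeed, a function orthogonal to all such sums does not
depend on the spins in $\Sigma$. By the first identity in~\eqref{eq:alg}, for even
$z\notin\Sigma$,
\begin{equation}\label{eq:phi}
 \phi=\phi^*\alpha_z+\phi\,\alpha'_z+\sum_{x\in\Sigma}\phi_x\frac{Q_{xz}}{v_z}\;,
 \qquad\phi^*=\sum_{x\in\Sigma}\phi_x(1-m_x\sg_x)\;.
\end{equation}
Write $\mu'$ for the expectation given the odd spins other than $s_{y'}$. Then
$\mu'[\phi^*]=\sum_x\mu'[\phi_xv_x]=\mu'[\phi\sum_x\sg_x]$.

First take $z$ at distance $3$ from $y'$, and multiply~\eqref{eq:phi} by
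$Z=\bar\alpha_y$ or $\bar\alpha'_y$. By~\eqref{eq:Q} and~\eqref{eq:second},
$\mu'[f\phi Z]$ is negligible for every $\phi$ as above. Next average~\eqref{eq:phi}
over $z\in\mathcal B_y$, and apply this fact to $\phi$ and to $\phi^*-\mu'[\phi^*]$. We
find that $\mu'[f\phi]-\mu'[\phi^*]\mu'[f\bar\alpha_y]$ is negligible.

Finally choose $\phi=s_{y'}/\mu'(s_{y'})$. For any $G$, $\mu'[\phi G]$ is then the
difference between the two values of $\mu[G|s]$. The first fact bounds
$\nabla_{y'}F_y$. It also allows us to replace $\mu'[f\bar\alpha_y]$ by $F_y$ in the
second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LR}]
It remains to prove~\eqref{eq:LR} and~\eqref{eq:LR2}. Consider a move erasing clusters
with $k$ sites in all. Let $A$ consist of the odd sites to be flipped in $s$, and of
the even sites with at least three neighbours among them. Suppose that each even site
of the clusters takes the majority value of its neighbours, ties being broken in favour
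of the neighbours outside $A$. This has conditional probability at least $2^{-k}$, and
then Lemma~\ref{lem:sweep} applies to $A$. We obtain a path of single flips
$s=s_0,s_1,\dots,s^\circ$ with $\mu(s)\le C2^k\mu(s_j)$. A move that flips $s_y$ is a
path of length one.

Up to translation, there are at most $N^{1/200}$ choices of a move and a step $j$. Fix
one, and change variables from $s$ to $s_j$. The term at $y$ then carries a weight
$w_y(s_j,s')$, which is $\zeta\mu(s)/\mu(s_j)$ if the move is allowed and $0$
otherwise. We claim that these weights, maximised over the next spin to be flipped,
satisfy the assumptions of Lemma~\ref{lem:flip}.

Add to $S$ the even sites along the row being swept. This gives a connected set $S_1$
of at most $C_1\ell$ sites, with $C_1$ absolute, outside which $|h_x|$ is the same for
$s$ and $s_j$. Fix $a_0=1/(400C_1)$. There are two cases.
\begin{itemize}
\item The pair $(s_j,s')$ has at least $\ell/160$ active sites in $S_1$. Then
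$|S_1\cap\cA|\ge2a_0|S_1|$, even after one more flip. By the definition of $\cN$, this
occurs for at most $C\ell^2\cN$ sites $y$.
\item Otherwise, $s$ has at least $7\ell/160$ active sites in $S_1$, and
\[
 \mu(s)/\mu(s_j)\le(2e^{-2\beta})^{7\ell/160}e^{4\beta\ell/160}\le N^{-10}\;.
\]
\end{itemize}
The claim follows. We now telescope $\hat f$ along the path, replace each $F_y(s_j)$ by
$F_y(s^\circ)$, and replace the latter by $u_y\hat f(s^\circ)$. Lemma~\ref{lem:flip}
bounds all errors and gives~\eqref{eq:LR}. The same weights give~\eqref{eq:LR2},
because $|u_y|\le|\lambda|+C\max d$.
\end{proof}

\section{Proofs: Interface states}

\subsection{Classification}\label{app:class}

We prove here the part of Proposition~\ref{prop:class} concerning uniqueness and
geometry. Existence, continuity and~\eqref{eq:stress} are obtained in
Appendix~\ref{app:stress}. Let $\Lambda$ be an interface state.

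\emph{Step 1: Peierls bounds.} If $K$ passes near the origin and the pair is modified
in $B_k(0)$, the new $K$ still meets $B_{Ck}(0)$. This event has measure $O(k^2)$. The
Peierls argument is thus available, up to polynomial factors.

It shows first that finite contours do not form an infinite linked chain, so that $\sg$
has an infinite contour. Next, suppose that an infinite contour visits the origin and
that $K$ is at distance $k$. The contour then passes through $ck$ stars, each of which
belongs to a finite cluster or carries an isolated flipped spin. Erasing these bounds
the measure of the event by $Ck^2q^k$. Hence the event that an infinite contour visits
the origin has finite measure, and we can condition on $\sg$. Given $\sg$, the law of
$\sg'$ is a Gibbs measure without infinite contour, that is, $\mu^+$ up to sign. Given
the infinite contours, the finite ones obey the usual bounds. In particular the
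densities of $K$ and of infinite contours are comparable.

\emph{Step 2: direction.} The Palm measure of infinite contours is finite, and
invariant under steps along the contour. By the ergodic theorem, each infinite contour
has a mean velocity, which is the same in its past and its future. An arc of $k$ steps
whose endpoints are within $\ell^1$-distance $k/2$ can be closed and erased. This event
has measure at most $Ck^2q^k$, so the velocity is not zero.

\emph{Step 3: one contour.} Suppose that there are several infinite contours. Join two
of them by a path of equal spins, and flip this path. The result contains a contour
with the past of some $\Gamma_1$ and the future of some $\Gamma_2\ne\Gamma_1$, where
both bordered the spin cluster containing the path. Finite modifications preserve null
sets, so $\Gamma_1$ and $\Gamma_2$ have the same velocity. The region between them is
then on the left of one and on the right of the other. This contradicts the orientation
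of contours.

The direction is unchanged by shifts and by finite modifications. We can therefore
disintegrate $\Lambda$ into interface states having a given direction.

\emph{Step 4: uniqueness.} Let $\Lambda_1,\Lambda_2$ be the $\sg$-marginals of two
states with the same direction, say not vertical. We work under
$\Lambda_1\otimes\Lambda_2$. Consider the difference between the maximal heights of the
two contours on the line $x_1=2i$. Under the product of the Palm measures it is an
integer sequence with stationary increments, and it is $o(i)$. Such a sequence returns
to its initial value infinitely often in both directions~\cite{De}. A finite
modification makes this value zero. Hence, almost everywhere, the two contours meet
infinitely often in both directions, and the regions between them are bounded.

Open each bond on which $(\sg^1,\sg^2)$ is constant and equal to $(+,-)$ or $(-,+)$,
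independently with probability $1-e^{-4\beta}$. An infinite open cluster would lie on
the plus side of one contour and on the minus side of the other. So all open clusters
are finite. Let $\mathcal G$ be generated by $\sg^1+\sg^2$ and the open bonds. Given
$\sg^1+\sg^2$, the disagreeing spins form an Ising model at inverse temperature
$2\beta$. Thus the measure is invariant under the exchange of $\sg^1$ and $\sg^2$ on
any one open cluster.

Let $E_{xy}\in\mathcal G$ be the event that $x$ is joined to infinity by sites that are
plus in both copies, and $y$ by sites that are minus in both. It has finite measure,
since both contours separate $x$ from $y$. By Step~1, applied in a cone on either side,
these events cover almost everything. We can thus condition on $\mathcal G$, and the
signs of the open clusters are then independent and fair. Flipping them all gives
$\Lambda_1\otimes\Lambda_2=\Lambda_2\otimes\Lambda_1$. Hence the two states are
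proportional.

\emph{Step 5.} By the ergodic theorem along the contour, invariant events coincide
almost everywhere with tail events. Restricting to them preserves the DLR equations, so
uniqueness implies ergodicity. The number of infinite clusters is then constant. It is
finite, since each has at least $cr$ sites in $B_r(0)$ for large $r$, while
$|K\cap B_r(0)|=O(r)$. It equals one, since a finite modification merges them.\qed

\subsection{Local limits}

From now on, $\E$ refers to the law $\hat f(s)\,\mu\otimes\mu$. It agrees with
$\nu\otimes\mu$ on the odd spins, and its entropy is at most $H(\nu|\mu)$. Let
\[
 \Lambda_N=\frac4N\sum_{x\in(2\Z)^2}\delta_{(x/N,\ \theta_x(\sg,\pm\sg',K,\bar s))}\;,
\]
tested against local functions that vanish unless $K$ is near the origin. For a radial
mollifier $\eta_r$ of radius $r$, put
\[
 G_x=\sum_{y\text{ odd}}\nabla\eta_r(x-y)\bar s_y\;,\qquad
 V^r_N=\frac1N\sum_x|G_x|\,\delta_{(x/N,\,-G_x/|G_x|)}\;.
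\]

\begin{lemma}\label{lem:local}
Along a subsequence, $(\chi_N,\Lambda_N)$ converges in law to
$(\chi,\int\delta_x\otimes\Lambda^n\,V(dx,dn))$, where $(\chi,V)$ is a phase
configuration. Moreover $V^r_N\to V$ as $N\to\infty$ and then $r\to\infty$.
\end{lemma}

\begin{proof}
Tightness follows from $\E|K|\le CN$. By Proposition~\ref{prop:LR},
\begin{equation}\label{eq:CE}
 \E_0\Bigl[\zeta\sum_{\rm moves}|\hat f(s)-\hat f(s^\circ)|\Bigr]\le N^{1/35}\;.
\end{equation}
Applying this to the erasure of medium clusters, we obtain
\begin{equation}\label{eq:medium}
 \E\bigl[\zeta\cdot\#\{\text{sites in medium clusters}\}\bigr]\le N^{1/30}\;.
\end{equation}
The event $\{\cN\le N\log N,\ |\lambda|\le N^{-1/4}\}$ has probability $1-o(1)$. On
this event, \eqref{eq:CE} lets us apply the Peierls argument to moves as if $\hat f$
were constant, with an additive error $N^{4/5}$ in expected counts. In particular, on
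this event,
\begin{equation}\label{eq:near}
 \E\,\#\{x\in K:\text{a small cluster of size $k$ meets }B_{r+10k}(x)\}
 \le C_rq^kN+N^{4/5}\;.
\end{equation}
So in the limit the marks $K$ and $\bar s$ are those defined by infinite clusters.

Next, $\sg'$ has no infinite contour in the limit. With probability $1-o(N^{-2})$, all
its contours are shorter than $\ell/100$. Erase one of length $k$ lying within distance
$r$ of $x\in K$. This gains a factor $e^{-2\beta k}$ and does not affect $\hat f$. Let
$S_0$ consist of the stars it met and of a path to $x$. After the erasure, one
possibility is that $S_0$ is linked to $K$, which contributes $C_rq^kN$ to the count.
Otherwise, the small clusters linked to $S_0$ contain a family of total size between
$\ell/2$ and $3\ell/2$. Erasing this family is a move, so these cases contribute $o(N)$
altogether.

We turn to the DLR equations, which are exact for the even spins and for $\sg'$. Let
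$F$ be a local function of $(s,s')$ and let $y$ be odd. Let $Z_N$ be $N^{-1}$ times a
smoothly weighted sum of the translates of $F(s,s')-F(s^y,s')\mu(s^y)/\mu(s)$. We sum
over those $x$ for which the component at $x$ of $\cA\cup B_r(x)$ has more than $\ell$
even sites. For large $r$, this restriction does not depend on the flipped spin, and a
flip changes $Z_N$ by $o(1)$. Hence~\eqref{eq:CE} gives $\E[\Psi Z_N\arctan Z_N]\to0$,
for every compactly supported Lipschitz function $\Psi$ of $(\cN/N,N^{1/4}\lambda)$. So
$Z_N\to0$ in probability, and the same argument covers the other spins.

The limit is thus almost surely a mixture of interface states. Summing the discrete
gradient of $\bar s$ against a smooth field gives $\int\chi\dv X=\int X\cdot n\,dV$.
Under $\Lambda^n$, the rescaled set $\{\bar s=1\}$ converges to a half-plane. Together
with $|G_x|\le Cr^{-2}|K\cap B_{2r}(x)|$ and the ergodic theorem, this gives the last
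claim.
\end{proof}

\subsection{Surface energy}\label{app:energy}

The following is a version of the skeleton bound of~\cite{DKS,PV}.

\begin{lemma}\label{lem:arcs}
The $\mu$-probability that the contours contain disjoint arcs from $x_i$ to $y_i$, for
$i=1,\dots,k$, is at most $4^{k+1}\prod_i\langle\sg_{x_i}\sg_{y_i}\rangle_{\beta^*}$,
with correlations taken on the dual torus.
\end{lemma}

\begin{proof}
Let $G$ be the hexagonal graph, with weight $e^{-2\beta}$ on the edges dual to bonds
and $1$ on the others. Let $Z(G)$ be the weighted sum of its even subgraphs. It is at
most four times the sum over those that are contour configurations. The
high-temperature expansion gives
\[
 \sum_{\Gamma:x\to y}\mathrm{weight}(\Gamma)\,Z(G\setminus\Gamma)
 \le\langle\sg_x\sg_y\rangle_GZ(G)\;.
\]
We iterate this bound, using Griffiths' inequality. Given the arcs, there are at most
$4^k$ choices of edges leaving their ends. The rest is a subgraph with prescribed
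sources, whose total weight is at most $Z(G\setminus\bigcup_i\Gamma_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}, part 2]
Call a cluster of $K$ \emph{dust} if its diameter is at most $\log^2N$. Record this as
a further mark. Since $\Lambda^n$ is ergodic and has a single infinite cluster, the
limit splits as $V=V_1+V_2$, where $V_2$ comes from dust. Erasing the dust changes
$\bar s$ on $o(N^2)$ sites, so $\int\chi\dv X=\int X\cdot n\,dV_1$.

Cut every dual edge independently with probability $1/R$. Among the resulting arcs of
contours of $\sg$, keep those that have length between $\sqrt R$ and $R^2$, come within
distance $R$ of a cluster of $K$ that is not dust, and stay at distance at least $3$
from the dust. Let $Y$ be the sum of $\tau$ over their displacements, and let $Y'$ be
the number of sites in dust. By Lemma~\ref{lem:local}, as $N\to\infty$ and then
$R\to\infty$,
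\[
 \frac{Y+Y'}N\ge\int\tau\,dV_1+c\int dV_2-o(1)\;,
\]
and there are at most $N/\sqrt R$ arcs, with high probability.

Restrict to the event that this last bound holds and that $|K|\le AN$. There are
$O(AN/\log^2N)$ clusters of $K$ that are not dust. So the set of boxes of side $R$ that
they meet can be chosen in $e^{CAN/R+o(N)}$ ways. The endpoints of the arcs can then be
chosen in $\exp(CN\log(AR)/\sqrt R)$ ways. For given endpoints, erase the dust, which
leaves the arcs intact. The total weight of all possible dust, multiplied by $e^{Y'}$,
is at most $\exp(N^2q^\ell)\le2$. Lemma~\ref{lem:arcs} and (E1) now give
$\E_0e^{Y+Y'}\le e^{o_R(1)N}$ on our event. By the entropy inequality, letting
$R\to\infty$ and then $A\to\infty$,
\[
 \mathsf e\ge\E\Bigl[\int\tau\,dV_1+c\int dV_2\Bigr]\;.
\]
It remains to subtract $\E\int X\cdot n\,dV_1$.
\end{proof}

\section{Proofs: Gibbs--Thomson law}

\subsection{The stress tensor}\label{app:stress}

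If $\sg_{y+e_1}\ne\sg_{y-e_1}$, then $m_y=\frac\gamma2(\sg_{y+e_2}+\sg_{y-e_2})$.
Summation by parts therefore gives, for every configuration and every function $\xi_1$,
\begin{multline}\label{eq:noether}
 \sum_y\xi_1(y)(\sg_{y+e_1}-\sg_{y-e_1})\tilde\sg_y
 =-\sum_y\bigl(\xi_1(y+e_1)-\xi_1(y)\bigr)\sg_y\sg_{y+e_1}\\
 +\frac\gamma2\sum_y\Bigl[\bigl(\xi_1(y+e_1+e_2)-\xi_1(y)\bigr)D^-_y
 +\bigl(\xi_1(y+e_1)-\xi_1(y+e_2)\bigr)D^+_y\Bigr]\;.
\end{multline}
We add the same identity for the second coordinate, and write the right-hand side as
$\sum_y\nabla\xi:T(y)$. For slowly varying $\xi$, this agrees with the usual meaning up
to second differences. Each term on the left has mean zero under any Gibbs measure.

\begin{proof}[End of the proof of Proposition~\ref{prop:class}]
Sample $\sg$ in the strip of (E2), with $a/L\to\alpha$, and $\sg'$ in the same strip
with plus boundary conditions. Define $K$ with $N=L$. The open contour has length
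$O(L)$ with exponential tails, and given this contour the others obey the Peierls
bounds. So away from the boundary, the mean of $\Lambda_N$ has subsequential limits,
which are mixtures of interface states.

Cut the open contour into arcs of $R$ steps. By the proof of Lemma~\ref{lem:arcs} and
by (E2), their total $\tau$-length is at most $\tau(a,L)+o_R(1)L$ with high
probability. By strict convexity, almost all arcs are nearly parallel to $(\alpha,1)$.
The limit is therefore $\Lambda^n$ times the length measure on a segment, with $\bt$
parallel to $(\alpha,1)$. This proves existence. As the limit is the same along every
sequence with $a/L\to\alpha$, it also proves continuity for $\bt_2>0$. The other
directions follow by symmetry.

Swapping shows that $\mathsf S(y)$ and $T(y)(\sg')-T(y)(\sg)$ have the same mean, away
from the boundary. By~\eqref{eq:noether}, the limiting stress on the segment has no
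divergence. Thus $\langle\mathsf S\rangle_nn=0$, and by symmetry of the matrix
$\langle\mathsf S\rangle_n=a(\bt)\,\bt\otimes\bt$.

Now take for $\xi_1$ the indicator of a row. We find that the sum $\Phi(a)$ of the
means of $T_{12}(\sg)$ along a row is the same for all rows. For $\sg'$ these means
vanish by reflection. Averaging over rows gives
$\Phi(a)\to-\langle\mathsf S_{12}\rangle_n/\bt_2$. In the top row the sum telescopes,
and $\Phi(a)$ is $\gamma$ times the mean of $\sg_{(a,L-1)}+\sg_{(a+1,L-1)}$. Let
$r_a=Z_L(a+1)/Z_L(a)$. Flipping one boundary spin shows that $r_a$ is the mean of
$e^{2\beta\sg_{(a+1,L-1)}}$, and $1/r_{a-1}$ is the mean of $e^{-2\beta\sg_{(a,L-1)}}$.
Hence
\[
 r_a-\frac1{r_{a-1}}=\Phi(a)\cosh2\beta\ \longrightarrow\ 2\sinh\varphi(\alpha)\;,
\]
which defines a continuous function $\varphi$.

The $r_a$ lie in $[e^{-2\beta},e^{2\beta}]$. If $\varphi\ne0$, the M\"obius map
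$r\mapsto2\sinh\varphi+1/r$ is hyperbolic, with fixed points $e^\varphi$ and
$-e^{-\varphi}$. Its only bi-infinite orbit in this interval is the constant
$e^\varphi$. If $\varphi=0$, then $r_ar_{a-1}\to1$. In both cases
$\frac12\log(r_ar_{a-1})\to\varphi(\alpha)$. Summing over $a$ and using (E2), we get
$\varphi=-p_1$. This is~\eqref{eq:stress} for $\mathsf S_{12}$. The other entries
follow from the rank-one form, symmetry and continuity. Finally $a(\bt)>0$, because
$p_i\bt_i\ge0$ and $p\cdot\bt=\tau>0$.
\end{proof}

\subsection{The virial identity}

For odd $y$, let $J_y(s)$ be the vector with components
$\mu[(\sg_{y+e_i}-\sg_{y-e_i})\tilde\sg_y|s]$. It has mean zero given the other odd
spins. It depends only on the curves through the neighbours of $y$, and vanishes if
there are none. Write $\Delta J_y=J_y(s)-J_y(s')$.

Add the four neighbours of $y$ to $\cA$, and let $\psi_y$ be the indicator that their
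component has more than $\ell$ sites. It does not depend on $s_y,s'_y$, and is invariant
under swaps. Let $\mathsf c$ run over the pairs of curve systems that can be inserted as
one new small cluster containing a neighbour of $y$. Let $w(\mathsf c)$ be the factor
by which the insertion multiplies $\mu(s)\mu(s')$. A superscript $\mathsf c$ denotes
values after insertion. Define
\[
 \rho_y=-\tfrac12\psi_yJ_y(s)\nabla_y\cM
 -\sum_{\mathsf c}w(\mathsf c)\,\psi_y^{\mathsf c}\,\Delta J_y^{\mathsf c}\,
 (\cM^{\mathsf c}-\cM)\;.
\]
Clusters of size $k$ contribute $O(q^k)$, so $\rho_y$ is bounded and quasilocal. At most
nine clusters are linked to the neighbours of $y$. Hence, up to $N^{-10}$, $\rho_y$
vanishes unless $y$ is within bounded distance of $K$ or of a medium cluster. The same
formula, with infinite clusters, defines a continuous function
$\rho(n)=\langle\rho\rangle_n$.

\begin{lemma}\label{lem:virial}
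Let $\xi(y)$ be a vector field depending on $(s,s')$, with $|\xi|\le C\zeta$, that
vanishes if $\cN>CN$. Assume that $\xi(y)$ changes by at most $N^{-1/2}\zeta$ under a
move at $y$. Then
\[
 \Bigl|\E\sum_y\bigl(\nabla\xi:\mathsf S(y)+u_y\,\xi(y)\cdot\rho_y\bigr)\Bigr|
 \le C\operatorname{osc}\xi+o(1)\;,
\]
where only sites within bounded distance of $K$ need to be kept. With $\nabla'_y$
denoting the flip of $s'_y$,
\[
 \operatorname{osc}\xi=\E\sum_y\Bigl[\psi_y\bigl(|\nabla_y\xi(y)|+|\nabla'_y\xi(y)|\bigr)
 +\sum_{\mathsf c}w(\mathsf c)\psi^{\mathsf c}_y\,|\xi^{\mathsf c}(y)-\xi(y)|\Bigr]\;.
\]
\end{lemma}

\begin{proof}
Take the conditional mean of~\eqref{eq:noether} given the odd spins. The terms with
even $y$ disappear. Evaluating at $\bar s$ and at $\bar s'$, we get
\[
 -\sum_y\nabla\xi:\mathsf S(y)=\sum_y\psi_y\,\xi\cdot\Delta J_y
 -\sum_{y\text{ next to a small cluster}}\psi_y\,\xi\cdot\Delta J_y\;.
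\]
In the first sum, $\mu(s)J_y(s)$ is odd under the flip of $s_y$. So
\[
 \E[\psi_y\,\xi\cdot J_y(s)]=-\tfrac12\E_0\bigl[\psi_yJ_y(s)\cdot\nabla_y(\hat f\xi(y))\bigr]\;,
\]
and similarly for $s'$. The mean of the second sum is
\[
 \E_0\sum_{y,\mathsf c}w(\mathsf c)\psi^{\mathsf c}_y\Delta J^{\mathsf c}_y\cdot
 (\hat f\xi(y))^{\mathsf c}\;.
\]
Exchanging the two components of $\mathsf c$ preserves $w(\mathsf c)\psi^{\mathsf c}_y$
and changes the sign of $\Delta J^{\mathsf c}_y$. We may thus replace
$(\hat f\xi)^{\mathsf c}$ by $(\hat f\xi)^{\mathsf c}-\hat f\xi$.

Only increments under moves and flips of $s'$ now appear. Those of $\xi$ give
$\operatorname{osc}\xi$. Those of $\hat f$ give $u_y\rho_y$, by~\eqref{eq:LR}.
By~\eqref{eq:LR2}, it does not matter at which end of the move $\xi$ is evaluated in
this term. Finally, sites near medium clusters contribute $o(1)$. This follows
from~\eqref{eq:medium} where $\max|u|\le N^{-1/4}$, and from~\eqref{eq:varpi} and
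$\cN\le CN$ elsewhere.
\end{proof}

The potential is only bounded in $H^1$, so we must show that $K$ does not concentrate.
Let $k(z)=\vartheta(8|z|)(|z|^2+1/N)^{-1/20}$ and
$I_N=N^{-2}\sum_{x,y\in K}k((x-y)/N)$.

\begin{lemma}\label{lem:riesz}
With $\Psi=\vartheta(\cN/AN)(1+N^2\lambda^2)^{-1/2}$, we have $\E[\Psi I_N]\le C_A$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:virial} to
\[
 \xi(y)=\frac\Psi N\sum_{x\in K}\frac{y-x}N\,k\Bigl(\frac{y-x}N\Bigr)\;.
\]
A flip at $y$ changes $K$ only within distance $C\ell$ of $y$, where the kernel is at
most $N^{-9/10}$. Insertions do not change $K$. Hence $\operatorname{osc}\xi\le C_A$.

Let $u_N^\circ$ be the linear interpolation of $N(u-\lambda)$. By~\eqref{eq:uH1},
$\E\|u_N^\circ\|^2_{H^1}\le C$. By Jensen's inequality, the logarithmic energy of
$N^{-1}\sum_{x\in K}\delta_{x/N}$, spread over lattice cells, is at most
$C_A\log(2+I_N)$ on the support of $\Psi$. Thus
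\begin{equation}\label{eq:trace}
 \sum_{y\text{ near }K}|u_y-\lambda|\le C_A\|u_N^\circ\|_{H^1}\sqrt{\log(2+I_N)}\;.
\end{equation}
With $Z_N=\E[\Psi I_N]$, it follows that
$|\E\sum\nabla\xi:\mathsf S|\le C_A(1+Z_N^{1/2})$.

Suppose that $Z_N\to\infty$ along a subsequence. The Jacobian of $zk(z)$ is
$k(z)\mathsf Q(z)+O(1)$, where $\mathsf Q$ is symmetric with eigenvalues in
$[\frac9{10},1]$. Give the term $y$ of $\Lambda_N$ the weight
\[
 \frac{\Psi}{Z_N}\Bigl(1+\frac1N\sum_{x\in K}k\Bigl(\frac{y-x}N\Bigr)\Bigr)\;,
\]
take expectations, and record $\mathsf Q((y-x)/N)$ as a mark. The bracket is
$O(N^{1/20})$. It changes by a factor $1+o(1)$ under bounded shifts and under all
modifications used in Lemma~\ref{lem:local}, while $\Psi$ changes by $O(\ell^2/N)$. The
errors $N^{4/5}$ of that lemma therefore remain $o(N)$, and the limit is a mixture of
the $\Lambda^n$. It is not zero, by the normalisation. By~\eqref{eq:stress},
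$Z_N^{-1}\E\sum\nabla\xi:\mathsf S$ tends to an integral of
$a(\bt)\,\bt\cdot\mathsf Q\bt$, which is positive. This is a contradiction.
\end{proof}

\subsection{Passage to the limit}\label{app:GT}

\begin{proof}[Proof of Theorem~\ref{thm:static}, part 3]
Pass to a subsequence along which $(\chi_N,\Lambda_N,u_N^\circ,N\lambda,\cN/N)$
converges in law. Here $u_N^\circ\to u^\circ$ in $H^{39/40}$,
$N\lambda\to\lambda_\infty\in[-\infty,\infty]$ and $\cN/N\to\cN_\infty$. Write
\[
 \mathsf S[\xi]=\int\nabla\xi:\langle\mathsf S\rangle_n\,dV\;,\qquad
 \rho[\xi]=\int\xi\cdot\rho(n)\,dV\;.
\]
The squared $H^{-39/40}$-norm of a measure dominated by
$CN^{-1}\sum_{x\in K}\delta_{x/N}$, spread over cells, is at most $C(I_N+|K|^2/N^2)$. So
on $\{|\lambda_\infty|<\infty\}$, Lemma~\ref{lem:riesz} shows that the marginal of $V$
is in $H^{-1}$, and that
$\sum(u_y-\lambda)\xi(y/N)\cdot\rho_y\to\rho[u^\circ\xi]$. By~\eqref{eq:trace}, these
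sums are uniformly integrable against the weight $\Psi$ of that lemma.

Let $\xi$ be smooth and let $F$ be a bounded Lipschitz cylinder function. We apply
Lemma~\ref{lem:virial} to
\[
 F(\chi_N,V_N^r)\,\vartheta(\cN/AN)\,G(N\lambda)\,\xi(y/N)\;,
\]
for functions $G$ with $|G'|\le C/L$ and $|G(x)|+|G'(x)|\le C_L/(1+|x|)$. A flip at $y$
changes $\bar s$ only inside the small clusters linked to the neighbours of $y$, before
or after the flip. It changes $F$ by at most $C/(rN)$ times the volume concerned.
By~\eqref{eq:CE}--\eqref{eq:near},
\[
 \limsup_N\operatorname{osc}\le\frac{C_{F,A,L}}r
 +\|F\|_\infty\Bigl(\frac{C_A}L+\frac{C\|G\|_\infty}A\Bigr)\;.
\]
We let $N\to\infty$ and then $r\to\infty$. The resulting bounds depend on $F$ only
through its supremum, so they extend to bounded measurable $F(\chi,V)$.

First let $G(x)=(1-\vartheta(x/L))/x$. By~\eqref{eq:trace} and Lemma~\ref{lem:riesz},
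all terms except the one containing $\lambda$ vanish as $L\to\infty$. We are left with
\[
 \E\bigl[F\,\vartheta(\cN_\infty/A)\,\rho[\xi]\,1_{\{|\lambda_\infty|=\infty\}}\bigr]=0\;.
\]
Thus $\lambda_\infty$ is almost surely finite on the event $\{\rho[\cdot]\not\equiv0\}$.

Next let $G(x)=\vartheta(x/L)$. By linearity we may use the field
$\rho[\xi']\xi-\rho[\xi]\xi'$, for which the term containing $\lambda_\infty$ cancels.
Take $F$ supported where $\rho[\cdot]\not\equiv0$ and where $V$ is bounded in $H^{-1}$.
Let $L\to\infty$, then $A\to\infty$. With
\begin{equation}\label{eq:udef}
 u=\E\bigl[u^\circ1_{\{|\lambda_\infty|<\infty\}}\,\big|\,\chi,V\bigr]\;,
\end{equation}
we obtain
$\rho[\xi'](\mathsf S[\xi]+\rho[u\xi])=\rho[\xi](\mathsf S[\xi']+\rho[u\xi'])$ almost
surely. After adding a random constant to $u$, this means that
\begin{equation}\label{eq:GT0}
 \mathsf S[\xi]+\rho[u\xi]=0\quad\text{for all }\xi\;,\qquad
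 \text{unless }\rho[\cdot]\equiv0\;.
\end{equation}

It remains to compute $\rho(n)$, which we do in equilibrium. Let $\Omega$ be a disc,
with $X$ and $\mathsf d$ as in Section~\ref{ssec:comp}. Let
$2m_*\mathsf h=\dv X-\mathsf d$ and $f\propto\exp(N^{-1}\sum_x\mathsf h(x/N)\sg_x)$. By
Taylor expansion, \eqref{eq:uH1}--\eqref{eq:LR2} hold for this density with $\lambda=0$
and $u_y=\mathsf h(y/N)/N$. Apart from the entropy bound, nothing else has been used
since Proposition~\ref{prop:LR}. The above argument with $F=G=1$ thus gives
$\E[\mathsf S[\xi]+\rho[\mathsf h\xi]]=0$. By (E3),
\[
 \mathsf e\le P(\Omega)+2m_*\E\int\mathsf h\,(\chi-1_\Omega)
 =\E\int\chi\dv X-\E\int\mathsf d\,(\chi-1_\Omega)\;.
\]
Part~2 then forces $\chi=1_\Omega$, and $V$ to be the length measure of $\partial\Omega$
with its outer normal. On $\partial\Omega$ we have $2m_*\mathsf h=H_\tau>0$.
Integrating~\eqref{eq:stress} by parts and using the continuity of $\rho$, we find
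\[
 \rho_i(n)=-\frac{4m_*}{\cosh2\beta}\cosh(p_i)\,n_i\qquad\text{for all }n\;.
\]
So~\eqref{eq:GT0} is~\eqref{eq:GT}.
\end{proof}

\section{Proofs: Conductivity}

\subsection{Closed forms}\label{app:closed}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Write $\omega(\sg,\eta)$ for the sum of $\omega$ along any path of exchanges from $\sg$
to $\eta$.

\emph{Step 1: long jumps.} By Lemma~\ref{lem:MP}, the squares of
$\omega(\sg,\sg^{xy})/|x-y|$ are uniformly integrable. Let $y(x)$ be the first minus
site at or to the right of $x$. Then $\omega(\sg^{y(0)},\sg^{y(x)})$ is an additive
cocycle on $(2\Z)^2$. It is integrable, since $y(x)-x$ has exponential tails. By the
ergodic theorem it equals $2\mathbf a\cdot x+o(|x|)$ in $L^1$, for some $\mathbf a$.
Subtracting the linear form with this $\mathbf a$, we may assume that
\begin{equation}\label{eq:sub}
 \|\omega(\sg,\sg^{xy})\|_2=o(|x-y|)\;.
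\end{equation}
We must now approximate $\omega$ by exact forms. The parameter $A$ is fixed while
$L\to\infty$, and is sent to infinity afterwards.

\emph{Step 2: gluing.} Let $\Box=[-L,L]^2$, and let $\eta,\eta',\eta''$ be independent
samples of $\mu^+$. Let $\Theta$ have the contours of $\eta$ in those connected
components of the union of the contours of $\eta$ and $\eta'$ that meet $\Box$, and the
contours of $\eta'$ elsewhere. Then $\Theta$, the configuration made of the remaining
contours, and $\eta''$ are again independent samples of $\mu^+$.

Let $\mathcal G$ be the event that the following conditions hold.
\begin{itemize}
\item All these components that meet $3\Box$ have at most $\delta\log L$ edges.
\item In every square of side $L^{1/4}$ in $3\Box$, the numbers of neutral sites of
either sign, in $\eta$ and in $\eta'$, are within a factor $1\pm L^{-1/10}$ of their
mean.
\item In the \emph{far box} $\Box+6Le_1$, $\eta'$ has at least $cL^2$ neutral sites,
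with total spin at most $AL$ in absolute value.
\end{itemize}
The first two fail with probability $O(L^{-50})$, and the third with probability at
most $C/A^2+o(1)$.

Suppose that $\sg$ differs from $\eta'$ only in $3\Box$, and that
$j=\frac12\sum(\sg-\eta')$ satisfies $|j|\le2AL$. Order the neutral sites of the far
box at random, and let $\sg^{[j]}$ result from flipping the first $|j|$ of those with
spin $\operatorname{sign}j$. Let $G(\sg)$ be the mean of $\omega(\eta',\sg^{[j]})$ over
the order. Neutral spins are fair coins given all the others. Comparing binomial
coefficients shows that on $\mathcal G$ this operation multiplies densities by at most
$C_A$, and that the next site to be flipped is dominated by a uniform one.

\emph{Step 3: local changes.} For $x\in2\Box$, take the components of the union of the
contours of $\eta,\eta',\eta''$ that meet $B_3(x)$. Let $k_x$ be their number of edges,
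and let $\Theta^\circ$ be $\Theta$ with its contours in these components erased. We
claim that, on $\mathcal G\cap\{|j|\le\frac32AL\}$, for $k\le\delta\log L$,
\begin{equation}\label{eq:Zx}
 \bigl\|(G(\Theta)-G(\Theta^\circ))1_{\{k_x=k\}}\bigr\|_2\le q^ko(L)+L^{1/3}\;.
\end{equation}
There are at most $C^k$ possibilities for the contours of the three copies in these
components. Fix one. Choose a \emph{near box} of side $L^{1/4}$, at distance of order
$L^{1/4}$ from $x$ and at least $L^{1/4}$ from $\partial\Box$. There $\Theta$ equals
$\pm\eta$ or $\pm\eta'$.

Starting from $\Theta^{[j]}$, erase the contours as in Lemma~\ref{lem:sweep}. Compensate
each flip in the near box, by the rule of Step~2. Every intermediate law is at most
$C_A\mu^+$, and every step is an exchange over a distance $O(L^{1/4})$. These steps
contribute $C_AC^kL^{1/4}\le L^{1/3}$. Then restore the near box by $O(k^2)$ exchanges
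with the far box. The contours are now erased, so that by the Peierls bounds for the
three copies, the intermediate measures are at most $C_Ae^{-2\beta k}\mu^+$.
By~\eqref{eq:sub} these steps contribute $q^ko(L)$, which proves~\eqref{eq:Zx}.

If $\eta$ is modified only within $B_2(x)$ or these components, then $\Theta^\circ$ is
unchanged. So~\eqref{eq:Zx}, applied before and after, bounds the change in
$G(\Theta)$.

\emph{Step 4: concentration.} Let $\phi=1_{\mathcal G}\,\vartheta(j/AL)$, and let
$G_0(\eta')$ be a median of $G(\Theta)$ given $\eta'$ and $\phi>0$. Let $W$ be $\phi$
times the truncation of $G(\Theta)-G_0$ at $\pm L^2$. It depends on $\eta$ only in
$4\Box$.

Given the orbit of $(\eta,\eta'')$ under swaps of components, $W(\eta)-W(\eta'')$ is an
odd function of independent fair signs. A swap at $x$ changes $j$ by $O(k_x^2)$. By the
Efron--Stein inequality and~\eqref{eq:Zx}, the variance of $W$ given $\eta'$ has mean
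at most $L^4(C/A^2+o(1))$. Zero is a conditional median of $W$, so the mean of $W^2$
obeys the same bound. Efron--Stein also shows that the mean of $j^2$ is $O(L^2)$.
Hence, with probability at least $1-C/A^2-o(1)$, we have $\phi=1$ and
$|G(\Theta)-G_0|\le L^2/2$.

\emph{Step 5: the exact form.} Let $F(\eta)$ be the mean of $4W/|\Box|$ over $\eta'$.
If a bond $b$ is inside $\Box$, at distance at least $5$ from $\partial\Box$, then
exchanging it in $\eta$ exchanges it in $\Theta$ and leaves $j$ unchanged. The
increment of $G(\Theta)$ is then the mean of $\omega_b(\Theta^{[j]})$. Approximating
$\omega_b$ by a bounded local function, we see that this is $\omega_b(\eta)+o(1)$ in
$L^2$, for all but $o(L^2)$ of these bonds. It is bounded in $L^2$ for the others. By
Step~4, the cutoff and the truncation cause an error $o_A(1)$.

For the remaining bonds, at distance $r$ from $\partial\Box$, $\Theta$ is unaffected
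unless $k_x\ge r-5$. By~\eqref{eq:Zx}, the sum over these bonds of $\|\nabla_bW\|_2$ is
at most $CL(o(L)+L/A)$. So the exact form built from $F$ is within $o_A(1)+o(1)$ of
$\omega$.

The last assertion follows by averaging $F$ over the four cosets of $(2\Z)^2$, and from
the symmetries of the lattice.
\end{proof}

\subsection{Lower bound on the dissipation}\label{app:slope}

For a neutral site $z$, let $z^+$ be the next neutral site to its right. For a closed
form, let $\mathcal X(\omega)$ be the density per site of
$-\frac12(\sg_{z^+}-\sg_z)\,\omega(\sg,\sg^{zz^+})$. By Lemma~\ref{lem:MP}, this
functional is continuous. On the exact form built from $F$, it is proportional to
$\mu^+[F\sum_z(\sg_{z^+}-\sg_z)]=0$. On the linear form it equals $\mathbf a_1$. Thus
$\kappa>0$, and $\mathcal X(\omega)=\mathbf a_1$ in Theorem~\ref{thm:closed}.

\begin{proof}[Proof of Theorem~\ref{thm:static}, part 4]
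Let $\Psi=F(\chi_N,V^r_N)\vartheta(N\lambda/L)$ with $F\ge0$ as before. Let
$\varphi\ge0$ be smooth, and assume that $\mathsf m=\lim\E\Psi\int\varphi$ is positive.
Along a subsequence, define for local $G$
\[
 W_b(G)=\lim_N4\sum_{x\in(2\Z)^2}\varphi(x/N)\,
 \E_0\bigl[\Psi\,2g\nabla_{x+b}g\ \bar s_xG(\bar s_x\theta_x\sg)\bigr]\;.
\]
By Cauchy--Schwarz and Lemma~\ref{lem:bulk}, $W_b(G)=\mathsf m\,\mu^+[\omega_bG]$ for a
form $\omega$ satisfying
\begin{equation}\label{eq:share}
 \mathsf m\|\omega\|^2\le\liminf_N2N^2\sum_b\varphi(b/N)\,
 \E_0\bigl[\Psi c_b(\nabla_bg)^2\bigr]\;.
\end{equation}
This form is closed. Indeed, the increments of $g$ along a cycle sum to zero. Moving
the factor $g$ along the cycle costs $O(\cD(g))$. The factor $\Psi$ changes by $o(1)$,
and $\bar s_x$ changes only for $o(N^2)$ sites $x$. We claim that its vector
$\mathbf a$ satisfies
\[
 \mathsf m\,\mathbf a_1
 =\lim_N\E\Bigl[\Psi\sum_{z\text{ neutral}}\varphi(z/N)\,\nu[\sg_{z^+}-\sg_z|s]\Bigr]
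 =\lim_N\E\Bigl[\Psi\int\varphi\,\partial_1u_N^\circ\Bigr]\;.
\]

For gaps $|z^+-z|\le R$, the first equality is the definition of $\mathcal X(\omega)$,
because exchanging neutral spins preserves $\mu$. Longer gaps contribute at most $C$
times the mean of $\sum\varpi_e$ along them. By Lemma~\ref{lem:bulk} they cover
$o_R(1)N^2$ sites, so this is $o_R(1)$ by~\eqref{eq:varpi}.

For the second equality, sum by parts along rows, and replace $\nu[\sg_z|s]$ by $u_z$.
By~\eqref{eq:uU}, the error is at most
\[
 \frac CN\,\E\Bigl[\Psi\sum_z|z^+-z|\,(\eps_{z^+}+\eps_*)\Bigr]\;.
\]
This tends to zero, since $\sum_z|z^+-z|^2\le N^3$ and $N|\lambda|\le2L$. Summing by
parts again, and treating long gaps as before, proves the claim.

The same holds for $\mathbf a_2$. We insert $\|\omega\|^2\ge\kappa|\mathbf a|^2$
in~\eqref{eq:share}, and sum over partitions of unity $\varphi$ and $F$. Letting
$r,L\to\infty$ gives, for the function $u$ in~\eqref{eq:udef},
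\[
 \kappa\sum_{F,\varphi}\frac{\bigl|\E[F\int\varphi\nabla u]\bigr|^2}{\E F\int\varphi}
 \le\mathsf D\;.
\]
The result follows by refining the partitions.
\end{proof}

\subsection{Continuity equation}\label{app:kin}

\begin{proof}[Proof of Lemma~\ref{lem:kin}]
Choose local functions $F=(F_1,F_2)$ that are $\eps$-optimal in~\eqref{eq:GK} for the
two directions. We may assume that $F$ is odd under the global flip. Indeed, replacing
$F(\sg)$ by $\varsigma F(\varsigma\sg)$, where $\varsigma$ is the majority spin in a
large box, causes an exponentially small error. Let $\mathcal G(t,\pi)$ be a smooth
function of $t$ and of finitely many $\langle\pi,\varphi_j\rangle$. Let $\mathcal G_N$
be obtained by replacing each of these by
\[
 \langle\pi_N,\varphi_j\rangle+N^{-3}\sum_x\nabla\varphi_j(x/N)\cdot F(\theta_x\sg)\;.
\]
By reversibility and Cauchy--Schwarz,
\[
 \Bigl|\frac d{dt}\nu^N_t[\mathcal G_N]-\nu^N_t[\partial_t\mathcal G_N]\Bigr|^2
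 \le\mathsf D_N(t)\,\frac{N^4}2\sum_b\nu^N_t\bigl[c_b(\nabla_b\mathcal G_N)^2\bigr]\;.
\]
The local functions in the last sum are even under the global flip. By
Lemma~\ref{lem:bulk}, the factor multiplying $\mathsf D_N$ is thus at most
$(\kappa+o_\eps(1))\,\nu^N_t\|\nabla\mathcal G'\|_2^2+o(1)$, where $\mathcal G'$ is the
functional derivative in $\pi$.

In view of~\eqref{eq:EP}, the laws of the profile are equicontinuous in $t$. So they
converge for all $t$ along a subsequence, and the entropies converge by Helly's
theorem. We may also assume that $\sqrt{\mathsf D_N}$ has a weak limit $\mathsf k$ in
$L^2(0,T)$. We let $\eps\to0$ and apply the Riesz representation theorem on the closure
of the functions $\nabla\mathcal G'$, which is stable under multiplication by functions
of $t$. This gives $w(t,\chi_t)$ with
\[
 \frac d{dt}\E\,\mathcal G=\E\,\partial_t\mathcal G
 -\kappa\,\E\int\nabla w\cdot\nabla\mathcal G'\;,\qquad
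 \kappa\,\E\|\nabla w\|_2^2\le\mathsf k^2\;.
\]
The energy inequality follows from~\eqref{eq:EP}, using weak lower semicontinuity for
one half of the dissipation and Fatou's lemma for the other.

Finally, let $\varphi\ge0$ be smooth, and let $Y=\int\varphi\chi$ or
$Y=\int\varphi(1-\chi)$. Use the test function $Y\vartheta(Y/\eps)\,\mathcal G$ and let
$\eps\to0$. It tends to zero uniformly, and we are left with
\[
 \int_0^T\E\Bigl[\mathcal G\,1_{\{Y=0\}}\int\nabla w\cdot\nabla\varphi\Bigr]dt=0\;.
\]
As $\mathcal G$ is arbitrary, $w$ is harmonic in every ball where $\chi_t$ is constant.
\end{proof}

\section{Proofs: Stability}\label{app:stab}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
We always have $\mathcal R\le C-\frac12\|\nabla u\|_2^2$. We may therefore assume that
$\|\nabla u\|_2\le C$ and that $\cE=\cE(\chi,V)$ is as small as we wish. Let
$\iota=\min(1,|n-\bar n|+|\mathsf d|)$ near $\bar\Gamma$, and $\iota=1$ elsewhere. By
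(E1), $\int\iota^2dV\le C\cE$. As $\cE\to0$, $\chi\to\bar\chi$ in $L^1$, and $V$
converges weakly to the length measure of $\bar\Gamma$ with normal $\bar n$. In
particular $V$ is not degenerate, and~\eqref{eq:GT} holds. By~\eqref{eq:stress} it has
the form
\begin{equation}\label{eq:div}
 \int a(\bt)\,\bt\otimes\bt:\nabla\xi\,dV=\int\xi\cdot d\mathsf f\;,\qquad
 |\mathsf f|\le C|u|\,V\;.
\end{equation}

\emph{Step 1: density bound.} Test with $\xi=\varphi(x_i)e_i$. The image of
$a\,\bt_i^2V$ on the $i$th axis then has a density bounded by $C(1+|\mathsf f|(\T))$.
Hence $\mathsf F=\sup V(B_r(x)\times S^1)/r$ is finite and obeys the same bound. The
trace inequality~\cite{Ma} states that
$\|v\|_{L^2(V)}\le C\mathsf F^{1/2}\|v\|_{H^1}$. Testing~\eqref{eq:GT} with an extension
of $\bar n$ bounds the mean of $u$ by $C(1+\mathsf F^{1/2})$. So
$\mathsf F\le C(1+\mathsf F^{1/2})$. We conclude that $\mathsf F\le C$,
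$\|u\|_{H^1}\le C$ and $|\mathsf f|(B_r(x))\le C\sqrt r$.

\emph{Step 2: the interface is a graph.} Fix a small $r$. Let $\phi$ be a cutoff between
$B_r(x_0)$ and $B_{2r}(x_0)$, and let $e$ be a unit vector. Test~\eqref{eq:div} with
$\varphi(e\cdot x)\phi(x)e$. We find that the image of $\phi\,a\,(e\cdot\bt)^2V$ under
$x\mapsto e\cdot x$ has the density
\[
 j_e(y)=\int_{\{e\cdot x<y\}}a\,(e\cdot\bt)(\bt\cdot\nabla\phi)\,dV+O(\sqrt r)\;.
\]
Suppose first that $x_0$ is at distance at least $r/4$ from $\bar\Gamma$, and use the
radius $r/16$. For small $\cE$, all the $j_e$ are $O(\sqrt r)$. Since $V$ has density at
least one on the reduced boundary $\Gamma$ of $\{\chi=1\}$, it follows that $\Gamma$
lies within distance $r/4$ of $\bar\Gamma$. Further away, $\chi=\bar\chi$.

Now let $x_0\in\bar\Gamma$, with tangent $\bt_0$ and normal $n_0$. For small $\cE$, the
weak convergence of $V$ gives, uniformly in $y$,
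\[
 j_{n_0}\le C\sqrt r\;,\qquad j_{\bt_0}\le a(\bt_0)+C\sqrt r\;.
\]
At almost every $x\in\Gamma\cap B_r(x_0)$, the derivative $V_x$ of $V$ with respect to
length on $\Gamma$ is a measure on $S^1$ of bounded mass, and $\int\bt\,dV_x$ is the
unit tangent to $\Gamma$. The first bound gives $\int(n_0\cdot\bt)^2dV_x\le C\sqrt r$.
So the tangent is within $Cr^{1/4}$ of $\pm\bt_0$, and
\[
 \int a\,(\bt_0\cdot\bt)^2dV_x\ge a(\bt_0)-Cr^{1/4}\;.
\]
By the second bound and the area formula, almost every line parallel to $n_0$ meets
$\Gamma\cap B_r(x_0)$ at most once. Therefore
$\Gamma=\{x+\mathsf h(x)\bar n(x):x\in\bar\Gamma\}$, where $\mathsf h$ has small
Lipschitz norm. By convexity of $\tau$, $\|\mathsf h\|^2_{H^1}\le C\cE$.

\emph{Step 3: first variation.} Let $Y$ be a smooth field supported near $\bar\Gamma$,
and let $\delta P_\Gamma(Y)=\int_\Gamma p\cdot(\bt\cdot\nabla)Y$ be the first variation
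of $P$. We claim that
\begin{equation}\label{eq:FV}
 \Bigl|\delta P_\Gamma(Y)-\int_\Gamma u\,Y\cdot n\Bigr|
 \le C\bigl(\cE+\cE^{1/2}\|u-\bar u\|_{L^2(V)}\bigr)\;.
\end{equation}
Let $\bar p(x)$ be the value of $p$ for the normal $\bar n(x)$. Use
$\xi_i=Y_i/\cosh\bar p_i$ in~\eqref{eq:GT}, and expand to first order in
$p-\bar p=O(\iota)$. The terms of order zero can be integrated by parts, since
$\int\bt\cdot\nabla\varphi\,dV=0$ for all $\varphi$. This gives
\begin{multline*}
 \int\bigl(p\cdot(\bt\cdot\nabla)Y-u\,Y\cdot n\bigr)dV\\
 =\sum_i\int(p_i-\bar p_i)Y_i\tanh(\bar p_i)\bigl(\bt\cdot\nabla\bar p_i+un_i\bigr)dV
 +O\Bigl(\int(1+|u|)\iota^2dV\Bigr)\;.
\end{multline*}
Here $\bt\cdot\nabla\bar p=-\bar un+O(\iota)$, so the right-hand side obeys the bound
in~\eqref{eq:FV}. On the left, the integrand is linear in $n$ up to $O(\iota^2)$. We can
thus replace $V$ by the length measure on $\Gamma$ at a cost $O(\cE)$, which proves the
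claim.

\emph{Step 4: the Dirichlet integrals.} Let $\Xi(x)=x+\mathsf h\bar n$, cut off away
from $\bar\Gamma$. It is bi-Lipschitz, maps $\bar\Gamma$ to $\Gamma$, and satisfies
$\|D\Xi-\mathrm{Id}\|_2\le C\cE^{1/2}$. The trace of $\bar\psi-\bar u\circ\Xi^{-1}$ on
$\Gamma$ has $H^1(\Gamma)$-norm at most $C\cE^{1/2}$. So there is a function $u_1$ with
$u_1=\bar\psi$ on $\Gamma$ and $\|u_1-\bar u\circ\Xi^{-1}\|_{H^1}\le C\cE^{1/2}$. Put
$v=u-u_1$. By Step~1, $\|u-\bar u\|_{L^2(V)}\le C(\|v\|_{H^1}+\cE^{1/2})$.
Applying~\eqref{eq:FV} to an extension of $\bar n$ controls a weighted mean of $v$ on
$\Gamma$, and we obtain
\begin{equation}\label{eq:v}
 \|v\|_{H^1}\le C\bigl(\|\nabla v\|_2+\cE^{1/2}\bigr)\;.
\end{equation}
As $w$ is harmonic off $\Gamma$, we have
$\int\nabla w\cdot\nabla\bar\psi=\int\nabla w\cdot\nabla u_1$. By Young's inequality,
\[
 \mathcal R\le-\tfrac12\|\nabla v\|_2^2-\int\nabla u_1\cdot\nabla v
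 -\int\partial_t\bar\psi\,(\chi-\bar\chi)\;.
\]
Let $Y$ now be a smooth extension of the normal velocity of $\bar\Gamma$. Changing
variables by $\Xi$ and using~\eqref{eq:MS}, we get
\[
 -\int\nabla u_1\cdot\nabla v=\int_\Gamma v\,Y\cdot n+O\bigl(\cE^{1/2}\|v\|_{H^1}\bigr)\;.
\]
On $\Gamma$, $v=u-\bar\psi$. By~\eqref{eq:FV} and~\eqref{eq:v}, we arrive at
$\mathcal R\le\mathcal Q(\mathsf h)+C\cE$, where
\begin{align*}
 \mathcal Q(\mathsf h)&=\delta P_\Gamma(Y)-\int_\Gamma\bar\psi\,Y\cdot n
 -\int\partial_t\bar\psi\,(\chi-\bar\chi)\\
 &=\delta P_\Gamma(Y)-\delta P_{\bar\Gamma}(Y)
 -\int\bigl(\partial_t\bar\psi+\dv(\bar\psi Y)\bigr)(\chi-\bar\chi)\;.
\end{align*}

\emph{Step 5.} The field $\partial_t+Y\cdot\nabla$ is tangent to the moving interface.
So $\partial_t\bar\psi+\dv(\bar\psi Y)$ is continuous across $\bar\Gamma$, and hence
Lipschitz. It follows that
$\mathcal Q(\mathsf h)=\int_{\bar\Gamma}\mathsf b\,\mathsf h+O(\|\mathsf h\|_{H^1}^2)$
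for a continuous function $\mathsf b$.

To see that $\mathsf b=0$, transport the graph of $\eps\mathsf h$, with $\mathsf h$
smooth, by the flow of $Y$. Then $\mathcal Q$ is the time derivative of
\[
 P(\{\chi=1\})-P(\Omega_t)-\int\bar\psi\,(\chi-\bar\chi)\;.
\]
This quantity is $O(\eps^2)$ at all times, because $\bar\psi=H_\tau$ on $\bar\Gamma$. So
the term of order $\eps$ vanishes. Therefore $\mathcal Q(\mathsf h)\le C\cE$, which
completes the proof.
\end{proof}

\tableofcontents

\end{document}
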